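\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FP}{\mathbf{P}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CK}{\mathcal{C}}
\newcommand{\BU}{\mathbf{U}}
\newcommand{\BJ}{\mathbf{J}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\rmre}{\operatorname{Re}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[Decay to the isothermal atmosphere]
{Large-time decay to the isothermal atmosphere for the Boltzmann equation in $\R^3_+$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The barometric Maxwellian is shown to be asymptotically stable for the nonlinear Boltzmann equation under constant gravity in a half space. We obtain the sharp decay rates and the leading term at large times, for all cutoff hard and soft potentials and for every mixture of specular and diffuse reflection at the ground.
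\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

According to Maxwell and Boltzmann, a gas at rest above a flat ground has a uniform temperature and a density which decreases exponentially with height. It is a basic question whether this isothermal atmosphere attracts the nearby solutions of the Boltzmann equation. Maxwellians are known to be stable on the torus \cite{Uk}, in the whole space \cite{UA}, in bounded domains \cite{Guo10,BG}, and under bounded potentials \cite{UYZ,Kim}. In each of these cases the equilibrium density is bounded from below. In an atmosphere the collisions die out with height, while the gas extends to infinity horizontally and has infinite mass. To our knowledge, even the global existence of solutions near this equilibrium has been open. We prove its asymptotic stability and determine how a localized disturbance disperses.

We write $x=(y,z)\in\R^2\times[0,\infty)$ and $v=(v_h,v_3)\in\R^2\times\R$. The equation is
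\begin{equation}\label{BE}
\pa_tF+v\cdot\nabla_xF-\pa_{v_3}F=Q(F,F),\qquad F(0,x,v)=F_0(x,v).
\end{equation}
At the ground we impose Maxwell's condition, with accommodation coefficient $\alpha\in[0,1]$:
\begin{equation}\label{BC}
F(t,y,0,v)=(1-\alpha)F(t,y,0,Rv)+\alpha\sqrt{2\pi}\,\mu(v)\,j[F](t,y),\qquad v_3>0.
\end{equation}
Here $Rv=(v_h,-v_3)$, and
$$
\mu(v)=(2\pi)^{-3/2}e^{-|v|^2/2},\qquad j[F](t,y)=\int_{v_3<0}F(t,y,0,v)|v_3|\,dv .
$$
The isothermal atmosphere is the steady solution
\begin{equation}\label{baro}
M=\rho(z)\mu(v)=(2\pi)^{-3/2}e^{-H},\qquad \rho(z)=e^{-z},\qquad H=z+\tfrac12|v|^2 .
\end{equation}
We have chosen units in which gravity and temperature equal one, and we have absorbed the density at the ground into the collision kernel. No physical parameter is assumed to be small.

The H-theorem says formally that $\iint(F\ln(F/M)-F+M)\,dxdv$ does not increase in time, which suggests convergence to $M$. The entropy production, however, is quadratic in the density. It therefore gives very little control of the upper atmosphere.

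\subsection{Notation}

The collision operator is
$$
Q(F_1,F_2)=\int_{\R^3}\int_{\mathbb S^2}B\,\big[F_1(v')F_2(v_*')-F_1(v)F_2(v_*)\big]\,d\omega\,dv_*,
$$
where $v'=v-((v-v_*)\cdot\omega)\omega$ and $v_*'=v_*+((v-v_*)\cdot\omega)\omega$. The angle between $v-v_*$ and $\omega$ is called $\theta$. We write $T=v_3\pa_z-\pa_{v_3}$ for the vertical transport operator, so that $TH=0$.

Let $(X(s),V(s))$, with $X=(Y,Z)$, be the path of a particle which falls freely, bounces specularly, and is at $(x,v)$ at time $t$. We omit the states with $z=v_3=0$. The energy $H$ is constant along the path, $Y(s)=y-(t-s)v_h$, and $(Z,V)$ does not depend on $y$. A \emph{flight} is the part of the path between two contacts with the ground. It lasts for the time $2\sqrt{v_3^2+2z}$. A \emph{mild solution} is absolutely continuous along every flight, satisfies the equation along it, and satisfies \eqref{BC} for $t>0$. Functions are Borel and defined everywhere, and $L^\infty$ norms are suprema.

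Our basic norms are
$$
\|h\|_{L^\infty L^p}=\|h\|_{L^\infty_{z,v}L^p_y}=\sup_{z,v}\|h(\cdot,z,v)\|_{L^p(\R^2_y)} .
$$
The horizontal Fourier transform is $\hat h(\xi)=\int e^{-i\xi\cdot y}h\,dy$. For functions of $(z,v)$ we put
$$
(g_1,g_2)=\int_0^\infty\!\!\int_{\R^3}g_1\overline{g_2}\,M\,dv\,dz,\qquad \|g\|^2=(g,g).
$$
We write $A\lesssim B$ for $A\le CB$, and $A\approx B$ if also $B\lesssim A$. The constants $C,c>0$ may change from line to line.

\subsection{Perturbation equation and main results}

Set $F=M+h$. Then $h$ satisfies \eqref{BC} and
\begin{equation}\label{pert}
\pa_th+v_h\cdot\nabla_yh+Th+\rho\nu h=\rho Kh+Q(h,h),
\end{equation}
where
$$
\nu(v)=\iint B\mu(v_*)\,d\omega dv_*,\qquad Kh=Q(\mu,h)+Q(h,\mu)+\nu h .
$$

\subsection*{Hypothesis on the collision kernel}
\emph{We assume that}
\begin{equation}\label{hyp}
B=|v-v_*|^\gamma B_0(\theta),\qquad -3<\gamma\le1,\qquad 0<B_0(\theta)\lesssim|\cos\theta|\quad\text{a.e.}
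\end{equation}
This covers hard spheres and all hard and soft potentials with Grad's cutoff.

\begin{theorem}\label{main}
Assume \eqref{hyp} and fix $\frac12<\beta<\beta_0<1$. There are $\eps_0,C>0$ such that the following holds for every $\alpha\in[0,1]$. If
$$
\eps=\|e^{\beta_0H}(F_0-M)\|_{L^\infty(L^1\cap L^\infty)}\le\eps_0,
$$
then \eqref{BE}--\eqref{BC} has a global mild solution, and
\begin{equation}\label{rates}
\|e^{\beta H}(F(t)-M)\|_{L^\infty L^p}\le C\eps\,(1+t)^{-1+\frac1p},\qquad 2\le p\le\infty .
\end{equation}
It is the only mild solution which is $O(e^{-cH})$, for some $c>0$, on each bounded time interval. If $F_0\ge0$, then $F\ge0$.
\end{theorem}

Since $\beta_0<1$, the datum may vanish at great heights, or be much larger than $M$ there.

The behavior at large times depends on which quantities the ground conserves. If $\alpha>0$ there is one mode, $e_0=1$, with speed $\mathsf c_0=0$. If $\alpha=0$ there are four. With $v_\parallel=\xi\cdot v_h/|\xi|$ and $v_\perp=(\xi_1v_2-\xi_2v_1)/|\xi|$, they are
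\begin{equation}\label{modes}
e_0=\sqrt{\tfrac27}\big(H-\tfrac72\big),\qquad e_1=v_\perp,\qquad e_\pm=\tfrac1{\sqrt2}\Big(v_\parallel\pm\tfrac{2}{\sqrt{35}}H\Big),
\end{equation}
with speeds $\mathsf c_0=\mathsf c_1=0$ and $\mathsf c_\pm=\pm\sqrt{7/5}$. The index $l$ will run over the modes.

\begin{theorem}\label{profile}
There are constants $\kappa_l>0$, depending only on $B$ and $\alpha$, with the following property. Let $F$ be as in Theorem \ref{main}, and define $\Theta$ by
$$
\hat\Theta(t,\xi)=\sum_l m_l\,e^{-i\mathsf c_l|\xi|t-\kappa_l|\xi|^2t}\,e_l,\qquad m_l=\iint e_l\,(F_0-M)\,dx\,dv .
$$
Then
$$
\big\|M^{-1/2}\big(F(t)-M-M\Theta(t)\big)\big\|_{L^2_{x,v}}=o(t^{-1/2})\qquad\text{as }t\to\infty .
$$
If $m_0\ne0$, then the left side of \eqref{rates} is at least $ct^{-1+1/p}$ for large $t$, for every $p\in[2,\infty]$.
\end{theorem}

Thus for $\alpha>0$ the excess mass takes the barometric profile in $(z,v)$ and spreads in $y$ like the heat kernel. Over a specular ground there are also long sound waves. Their speed is $\sqrt{7/5}$, whereas sound in the same gas without gravity has speed $\sqrt{5/3}$.

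\subsection{Historical discussion}

Liu and Yu \cite{LYu} studied the diffusion produced by gravity and a diffusely reflecting ground in a gas without collisions. For the nonlinear equation, the closest result known to us is that of Chen, Duan and Zhang \cite{CDZ}. They treat a gas between two infinite diffusely reflecting plates, with no force, and obtain the decay rate of the two dimensional heat equation. For the half space without a force see \cite{CCD}. Kim \cite{Kim} treated large bounded potentials in a periodic box.

Unbounded potentials have been studied when they confine the gas in every direction. Hypocoercivity for linear models whose collision frequency does not depend on $x$ is proved in \cite{CDHMMS}. With the true, degenerate collision frequency, Cao, He and Ji \cite{CHJ} proved nonlinear stability for the Landau equation in a harmonic potential, and He, Ji and Li \cite{HJL} studied linear stability for the Boltzmann equation in radial potentials. In these problems the mass is finite, and there are no long waves.

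Our starting point is the work of Strain and Zhu \cite{SZ} on the relativistic equation with soft potentials in $\R^3$. Their key idea is to take the $L^2$ norm in space first and the supremum in momentum afterwards. Minkowski's inequality then carries the inner norm through the iterated Duhamel formula of Vidav \cite{Vid} and Guo \cite{Guo10}, and the decay obtained by Fourier analysis passes to a space adapted to the nonlinearity. The argument needs translation invariance only in the inner variables. We therefore move the height to the outside, together with the velocity. The analogy with soft potentials is close: every particle returns to the ground, so that the collision frequency, averaged along a path, degenerates only like a power of $H$.

Two further steps are required. First, the time-frequency inequality of \cite{Kaw,DS,SZ} has to be proved for a whole column of gas. We obtain it from a rigidity estimate near the ground and a multiplier which carries this estimate upwards. Second, the nonlinear argument of \cite{SZ} needs decay strictly faster than $t^{-1/2}$ in $L^2$, and here the rate is exactly $t^{-1/2}$. We use the conservation laws of $Q$, through which only the square of the source has to be integrable in time.

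Several other tools are borrowed. The interpolation between weights and decay follows \cite{SG,SZ}. Gaussian weights which decrease in time are used for soft potentials in \cite{LYa}. Space-time inequalities in negative Sobolev norms are used for hypocoercivity in \cite{AAMN}. Our computation of the local Maxwellian solutions is the classical one, as in \cite{CDHMMS}. Theorem \ref{profile} is an analogue of the fluid approximation of \cite{EP}.

Section \ref{sec2} treats the linear problem in $L^2$, one frequency at a time. Sections \ref{sec3} and \ref{sec4} give its decay in $L^\infty L^2$ and in $L^\infty L^\infty$. Theorem \ref{main} is proved in Section \ref{sec5}, and Theorem \ref{profile} in Section \ref{sec6}.

\section{Linear decay theory in $L^2_{z,v}L^2_y$}\label{sec2}

In Sections \ref{sec2}--\ref{sec4} we study the linear problem
\begin{equation}\label{lin}
\pa_th+v_h\cdot\nabla_yh+Th+\rho\nu h=\rho Kh+S,\qquad h(0)=h_0,
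\end{equation}
with the boundary condition \eqref{BC}. We use the weight
\begin{equation}\label{weight}
w=w(t,H)=e^{\vartheta(t)(1+H)},\qquad \vartheta(t)=\beta+(\beta_0-\beta)(1+t)^{-1/5}.
\end{equation}
We assume that the source is microscopic, which means $\int S\,(1,v,|v|^2)\,dv=0$, and that
\begin{equation}\label{data}
\|w(0)h_0\|_{L^\infty L^p}\le\CA,\qquad
\Big\|\frac{wS(t)}{\rho^{1/2}\nu}\Big\|_{L^\infty L^p}\le\CA\,(1+t)^{-2+\frac1p}
\end{equation}
for $p=1$ and $p=\infty$, and hence for $p=2$. Lemma \ref{exist} below, whose proof does not use the present section, provides a solution with $\|wh\|_{L^\infty(L^1\cap L^\infty)}$ bounded on bounded time intervals. Until Section \ref{sec6}, constants do not depend on $\alpha$ unless this is indicated.

Fix $\xi\in\R^2$ and put $g=\hat h(\xi)/M$. With $Lg=-\mu^{-1}[Q(\mu,\mu g)+Q(\mu g,\mu)]$ and $g_\flat=\sqrt{2\pi}\,j[\mu g]$ we have
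\begin{equation}\label{geq}
\begin{gathered}
\pa_tg+i\xi\cdot v_h\,g+Tg=G,\qquad G=-\rho Lg+\hat S/M,\\
g(t,0,v)=(1-\alpha)g(t,0,Rv)+\alpha g_\flat(t),\qquad v_3>0 .
\end{gathered}
\end{equation}
Let $\delta=(2\beta-1)/12$ and $\chi=e^{-\delta H}$, and define
$$
E=\|g\|^2,\quad W=\|e^{3\delta H}g\|^2,\quad \Sigma=\|(\rho\nu)^{-1/2}\hat S/M\|^2,\quad \|g\|_\chi=\|\chi^{1/2}g\| .
$$
These are finite because $w^{-2}M^{-1}\lesssim e^{-12\delta H}$. Note that $|(g,\phi)|\le C_\phi\|g\|_\chi$ for every polynomial $\phi(z,v)$.

\begin{theorem}\label{thmL2}
Let $\lambda=\min\{1,|\xi|^2\}$. For $0\le s\le t$,
\begin{gather}
E(t)\le E(s)+C\int_s^t\Sigma,\label{mono}\\
E(t)\lesssim(1+\lambda t)^{-3}\sup_{[0,t]}W+\int_{t/64}^t\Sigma .\label{L2decay}
\end{gather}
Estimate \eqref{L2decay} also holds, with $\lambda=1$, when $E,W,\Sigma$ are replaced by their integrals over $|\xi|\ge1$.
\end{theorem}

In Section \ref{s21} we estimate the solution in a layer above the ground. In Section \ref{s22} we extend the estimate to the whole column, and in Section \ref{s23} we interpolate.

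\subsection{Energy bound and macroscopic equations}\label{s21}

Let $\FP$ be the orthogonal projection in $L^2(\mu\,dv)$ onto the span of $1,v,|v|^2$, and let $g^\perp=g-\FP g$. We use the following classical facts.

\begin{lemma}[\cite{Grad,Guo03}]\label{known}
For each $c>0$ one has $\iint Be^{-c|v_*|^2}d\omega dv_*\approx\nu(v)\approx(1+|v|)^\gamma$. The operator $L$ is symmetric in $L^2(\mu\,dv)$, $\FP L=0$, and
$$
\int Lg\,\bar g\,\mu\,dv\gtrsim\int\nu|g^\perp|^2\mu\,dv\gtrsim\int\nu^{-1}|Lg|^2\mu\,dv .
$$
\end{lemma}

The vertical motion preserves $M\,dzdv$. Integration along flights therefore gives Green's formula
\begin{equation}\label{green}
\frac d{dt}\iint fM\,dzdv=\iint(\pa_t+T)f\,M\,dzdv+\int v_3f(t,0,v)\mu\,dv .
\end{equation}
It holds for a.e.\ $t$ if $f$ is absolutely continuous along flights and if $f$ and $(\pa_t+T)f$ are $O(e^{cH})$ with $c<1$. Up to powers of $1+H$, both $g$ and $G$ are $O(e^{(1-\beta)H})$. Since $2(1-\beta)<1$, the formula applies to all the linear and quadratic expressions below.

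The boundary condition gives
\begin{equation}\label{flux}
\int v_3g\mu\,dv=0,\qquad \int v_3|g|^2\mu\,dv=-\alpha(2-\alpha)\int_{v_3<0}|g-g_\flat|^2|v_3|\mu\,dv
\end{equation}
at $z=0$. Define the dissipation
$$
D=\|(\rho\nu)^{1/2}g^\perp\|^2+\alpha\int_{v_3<0}|g(t,0,v)-g_\flat|^2|v_3|\mu\,dv .
$$
Since $S$ is microscopic, $\FP G=0$ and $|(\hat S/M,g)|\le(\Sigma D)^{1/2}$. Hence \eqref{green} with $f=|g|^2$ and Lemma \ref{known} yield
\begin{equation}\label{energy}
E'+cD\le C\Sigma,\qquad \|(\rho\nu)^{-1/2}G\|^2\lesssim D+\Sigma .
\end{equation}
This proves \eqref{mono}. For any interval $I=[s_1,s_2]$ it also gives
\begin{equation}\label{EI}
\sup_IE+\int_I(D+\Sigma)\lesssim\CE_I,\qquad\text{where}\quad\CE_I=E(s_1)+\int_I\Sigma .
\end{equation}

We next estimate $\FP g$ in a layer. Let $\CN=\operatorname{span}\{1,v_1,v_2,H\}$.

\begin{lemma}\label{layer}
Fix $\ell\ge1$. For $J=(t_0,t_0+1)$ put $d^2=\int_J(D+\Sigma)$ and $\tn f^2=\int_J\|\ind_{z<\ell}f\|^2dt$. The following hold with constants independent of $t_0\ge0$ and $\xi$.
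\begin{enumerate}
\item[(i)] If $\xi_0>0$ and $|\xi|\ge\xi_0$, then $\tn{\FP g}\le C_{\xi_0}d$.
\item[(ii)] If $|\xi|\le1$, there are $\psi_0\in\CN$ and $a_0\in\CC$, independent of $t\in J$, such that
$$
\tn{\FP g-\psi_0}\lesssim d+|\xi|\,\tn{\FP g},\qquad |\xi|\,\tn{\FP g-a_0}\lesssim d .
$$
\end{enumerate}
\end{lemma}

\begin{proof}
We may translate time so that $t_0=0$. Let $\mathbb D\subset\R^2$ be the unit disc and $O=J\times\mathbb D\times(0,\ell)$. The function $g^\sharp=e^{i\xi\cdot y}g$ satisfies
$$
(\pa_t+v\cdot\nabla_x-\pa_{v_3})\FP g^\sharp=e^{i\xi\cdot y}G-(\pa_t+v\cdot\nabla_x-\pa_{v_3})(g^\sharp)^\perp .
$$
Write $\FP g^\sharp=a+b\cdot v+\frac c2|v|^2$, and let $u=(a,b,c)\in L^2(O)^5$. The left side is a cubic polynomial in $v$. Its coefficients are given by
$$
\mathsf Au=\Big(\pa_ta-b_3,\quad \pa_tb+\nabla_xa-(0,0,c),\quad \nabla_x^sb+\tfrac12\pa_tc\,\mathrm{Id},\quad \nabla_xc\Big),
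$$
where $\nabla^s_x$ is the symmetric gradient. We extract them by integrating against polynomials times $\mu$. The right side then becomes a sum of moments of $e^{i\xi\cdot y}G$ and $(g^\sharp)^\perp$, and of first derivatives in $(t,x)$ of such moments. Since $\rho\approx1$ on $O$, \eqref{energy} gives
\begin{equation}\label{Au}
\|\mathsf Au\|_{H^{-1}(O)}\lesssim d .
\end{equation}
By \eqref{green} and the first identity in \eqref{flux}, $u$ belongs to the closed subspace $\mathcal X$ of $L^2(O)^5$ defined by
\begin{equation}\label{noflux}
\int_O\rho\,\big[(a+\tfrac32c)\pa_t\phi+b\cdot\nabla_x\phi\big]=0\qquad\text{for all }\phi\in C_c^\infty(J\times\mathbb D\times[0,\ell)).
\end{equation}

Let $\mathsf A_0$ be $\mathsf A$ without its two terms of order zero. We claim that every third derivative of $u$ in $(t,x)$ is a linear combination of second derivatives of $\mathsf A_0u$. The identity
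$$
\pa_i\pa_jb_k=\pa_i(\nabla^s_xb)_{jk}+\pa_j(\nabla^s_xb)_{ik}-\pa_k(\nabla^s_xb)_{ij}
$$
expresses $\nabla_x^2b$ by first derivatives of the last two components of $\mathsf A_0u$. Also $\pa_t^2b=\pa_t(\pa_tb+\nabla_xa)-\nabla_x\pa_ta$. A third derivative contains two derivatives in $x$ or two in $t$, so the claim holds for $b$. It follows for $a$ and $c$, because each of their first derivatives is a combination of $\mathsf A_0u$ and first derivatives of $b$.

The inequality of Ne\v cas \cite{Ne,AG} states that $\|f\|_{H^m}\lesssim\|\nabla f\|_{H^{m-1}}+\|f\|_{H^{m-1}}$ on a bounded Lipschitz domain, for every integer $m$. Applying it three times on $O$, we obtain
$$
\|u\|_{L^2}\lesssim\|\nabla^3_{t,x}u\|_{H^{-3}}+\|u\|_{H^{-1}}\lesssim\|\mathsf Au\|_{H^{-1}}+\|u\|_{H^{-1}} .
$$
It follows that
\begin{equation}\label{peetre}
\operatorname{dist}_{L^2}(u,\mathcal X\cap\ker\mathsf A)\lesssim\|\mathsf Au\|_{H^{-1}}\qquad\text{for all }u\in\mathcal X .
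\end{equation}
Indeed, otherwise there are unit vectors $u_n\in\mathcal X$, orthogonal to $\mathcal X\cap\ker\mathsf A$, with $\mathsf Au_n\to0$. A subsequence converges in $H^{-1}$ by compactness, hence in $L^2$ by the previous inequality, and its limit gives a contradiction.

We now compute $\mathcal X\cap\ker\mathsf A$. The last two equations give $c=c(t)$ and $b=-\frac12c'x+\Omega(t)x+b^0(t)$ with $\Omega$ skew. Condition \eqref{noflux} forces $b_3=0$ at $z=0$. Thus $b^0_3=0$, and $\Omega$ is an infinitesimal rotation about the vertical axis. The second equation gives $\Omega'=0$ and $a=cz+\frac14c''|x|^2-(b^0)'\cdot x+a^0(t)$. The first equation becomes
$$
\tfrac14c'''|x|^2+\tfrac32c'z-(b^0_h)''\cdot y+(a^0)'=0 .
$$
So $c$ and $a^0$ are constant and $b^0$ is affine in $t$. By \eqref{Au} and \eqref{peetre} there are therefore $\psi_1\in\CN$, $p\in\CC^2$ and $p_0\in\CC$ with
\begin{equation}\label{rigid}
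\int_{\mathbb D}\tn{e^{i\xi\cdot y}\FP g-\psi_1-p\cdot(y-tv_h)-p_0(y_1v_2-y_2v_1)}^2dy\lesssim d^2 .
\end{equation}

The distance in $L^2(\mathbb D)$ from $e^{i\xi\cdot y}$ to the affine functions is continuous in $\xi$, is positive for $\xi\ne0$, and tends to $\sqrt\pi$ as $|\xi|\to\infty$. Hence \eqref{rigid} implies (i).

For $|\xi|\le1$ we have $\int_{\mathbb D}e^{i\xi\cdot y}dy=\pi n_0$ and $\int_{\mathbb D}ye^{i\xi\cdot y}dy=\frac\pi4in_1\xi$, with $n_0,n_1\approx1$. Integrating the function in \eqref{rigid} against $1$ and against $y$, we find
$$
\tn{n_0\FP g-\psi_1+t\,p\cdot v_h}+\tn{in_1\xi\,\FP g-p-p_0(v_2,-v_1)}\lesssim d .
$$
In the second term, take the component along a unit vector orthogonal to $\xi$. Since $v_h$ is orthogonal to the constants, this gives $|p_0|\lesssim d$. The second term now yields the second estimate in (ii), and also $|p|\lesssim d+|\xi|\tn{\FP g}$. The first term then yields the first estimate.
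\end{proof}

\subsection{Weighted time-frequency inequality}\label{s22}

Let $\CN_\alpha=\CN$ if $\alpha=0$, and let $\CN_\alpha$ be the space of constants if $\alpha>0$. Let $\Pi_\alpha$ be the projection onto $\CN_\alpha$ which is orthogonal for $(\cdot,\cdot)$.

\begin{proposition}\label{tf}
For every $\xi$ and every interval $I=[s_1,s_2]$,
\begin{equation}\label{obs}
\lambda\int_I\|g\|_\chi^2\lesssim\CE_I .
\end{equation}
Moreover there is $\xi_0>0$ such that, for $|\xi|\le\xi_0$,
\begin{equation}\label{obs2}
\int_I\|g-\Pi_\alpha g\|_\chi^2\le C_\alpha\CE_I .
\end{equation}
\end{proposition}

\begin{proof}
If $|I|<1$, both statements follow from \eqref{EI}. Otherwise we cover $I$ by unit subintervals with overlap at most two, and Lemma \ref{layer} applies on each of them.

\medskip\noindent\emph{Estimate on the upper atmosphere.}
Let $\psi(t)\in\CN$ be absolutely continuous with $|\psi|^2\lesssim E$, where $|\cdot|$ is a norm on $\CN$. Put $\tilde g=g-\psi$. Since $T\psi=0$,
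\begin{equation}\label{gtilde}
(\pa_t+i\xi\cdot v_h+T)\tilde g=\tilde G,\qquad \tilde G=G-\psi'-i\xi\cdot v_h\psi .
\end{equation}
The multiplier $\phi=v_3(1-\rho)\chi$ is bounded, vanishes on the ground, and satisfies $T\phi=-\chi+\rho(1+v_3^2)\chi$. By \eqref{green},
$$
\frac d{dt}(\phi\tilde g,\tilde g)+\|\tilde g\|_\chi^2=\iint\rho(1+v_3^2)\chi|\tilde g|^2M\,dzdv+2\rmre(\tilde G,\phi\tilde g).
$$
By \eqref{energy}, the last term is at most $\frac14\|\tilde g\|_\chi^2+C(D+\Sigma+|\psi'|^2+|\xi|^2|\psi|^2)$. In the integral we write $\tilde g=g^\perp+\FP\tilde g$. The part $g^\perp$ contributes at most $CD$, because $(1+v_3^2)\chi\lesssim\nu$. For the other part we use
$$
\int(1+v_3^2)|\FP\tilde g|^2\mu\,dv\lesssim\int e^{-\delta|v|^2/2}|\tilde g|^2\mu\,dv .
$$
Thus the region $z>\ell$ contributes at most $Ce^{-\ell}\|\tilde g\|^2_\chi$. We fix $\ell\ge1$ with $Ce^{-\ell}\le\frac14$ and integrate in time:
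\begin{equation}\label{upper}
\int_I\|\tilde g\|_\chi^2\lesssim\CE_I+\int_I\Big(\|\ind_{z<\ell}\FP\tilde g\|^2+|\psi'|^2+|\xi|^2|\psi|^2\Big).
\end{equation}
With $\psi=0$ and Lemma \ref{layer}(i), this proves \eqref{obs} for $|\xi|\ge\xi_0$, for any choice of $\xi_0>0$. From now on $|\xi|\le\xi_0$, with $\xi_0$ small.

\medskip\noindent\emph{Estimate on the vertical profile.}
Fix a nonzero $\zeta\ge0$ in $C_c^\infty((0,1))$. Let
$$
\psi(t)=A_0+A_1v_1+A_2v_2+A_3H
$$
be the orthogonal projection of $g(t)$ onto $\CN$ in $L^2(\zeta(z)M\,dzdv)$. It is also the projection of $\FP g$. The projection is bounded for the norm $\|\ind_{z<\ell}\cdot\|$ and fixes $\CN$. Hence Lemma \ref{layer}(ii) gives
\begin{equation}\label{loc}
\int_I\|\ind_{z<\ell}\FP\tilde g\|^2\lesssim\CE_I+|\xi|^2\int_I|\psi|^2,\qquad |\xi|^2\sum_{k=1}^3\int_I|A_k|^2\lesssim\CE_I .
\end{equation}
In the first estimate we wrote $\FP g=\FP\tilde g+\psi$ and absorbed a term, using the smallness of $\xi_0$. For $e\in\{1,v_1,v_2,H\}$, Green's formula gives
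$$
\frac d{dt}(g,\zeta e)=(g,v_3\zeta'e)-i(\xi\cdot v_hg,\zeta e).
$$
Here $(\psi,v_3\zeta'e)=0$ by parity in $v_3$. Therefore $|\psi'|^2\lesssim\|\ind_{z<\ell}\FP\tilde g\|^2+D+|\xi|^2|\psi|^2$. Together with \eqref{upper} and \eqref{loc}, this shows that
\begin{equation}\label{vert}
\int_I\big(\|\tilde g\|_\chi^2+|\psi'|^2\big)\lesssim\CE_I+|\xi|^2\int_I|\psi|^2 .
\end{equation}

\medskip\noindent\emph{Estimate on $A_0$.}
Let $m=(g,1)$ and $q=(g,v_h)$ be the mass and the horizontal momentum of the column, and put $\eta=\|\tilde g\|_\chi+|A_1|+|A_2|+|A_3|$. Then $m=A_0+O(\eta)$ and $q=O(\eta)$. In the balance law for $q$, the boundary term is $\alpha\int_{v_3<0}v_h(g_\flat-g)|v_3|\mu\,dv=O(D^{1/2})$. Thus
$$
m'=-i\xi\cdot q,\qquad q'=-i\xi A_0+O(|\xi|\eta+D^{1/2}).
$$
These equations imply
$$
\frac d{dt}\rmre(im\,\xi\cdot\bar q)+\tfrac12|\xi|^2|A_0|^2\le C(|\xi|^2\eta^2+D).
$$
We integrate, and use $|m||q|\lesssim E$, \eqref{loc} and \eqref{vert}. The result is
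$$
|\xi|^2\int_I|\psi|^2\lesssim\CE_I+|\xi|^4\int_I|\psi|^2 .
$$
We fix $\xi_0$ so that the last term can be absorbed. Returning to \eqref{vert}, we obtain
\begin{equation}\label{all}
\int_I\big(\|\tilde g\|_\chi^2+|\psi'|^2+|\xi|^2|\psi|^2\big)\lesssim\CE_I .
\end{equation}
This proves \eqref{obs}. Since $\Pi_\alpha$ is bounded for $\|\cdot\|_\chi$, it also proves \eqref{obs2} when $\alpha=0$.

\medskip\noindent\emph{Estimate on $A_1,A_2,A_3$ when $\alpha>0$.}
For $k=1,2,3$ choose a real $\phi_k\in C_c^\infty([0,\infty)\times\{v_3<0\})$ such that $\int(\phi_k\psi)(0,v)|v_3|\mu\,dv=A_k$ for every $\psi\in\CN$. This is possible by linear independence, and the functional annihilates constants. Green's formula and \eqref{gtilde} give
$$
\frac d{dt}(\tilde g,\phi_k)=A_k+O\Big(\|\tilde g\|_\chi+|\psi'|+|\xi||\psi|+(\alpha^{-1}D+\Sigma)^{1/2}\Big).
$$
Multiply by $\bar A_k$ and integrate by parts in time. Since $|(\tilde g,\phi_k)|\lesssim\|\tilde g\|_\chi$ and $|A_k'|\lesssim|\psi'|$, \eqref{EI} and \eqref{all} give $\int_I|A_k|^2\le C_\alpha\CE_I$. Hence $\int_I\|g-A_0\|_\chi^2\le C_\alpha\CE_I$, and \eqref{obs2} follows.
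\end{proof}

\subsection{Proof of the time decay}\label{s23}

\begin{proof}[Proof of Theorem \ref{thmL2}]
It remains to prove \eqref{L2decay}. For $\tau\ge1$, splitting at $e^{\delta H}=\tau^{1/2}$ gives
\begin{equation}\label{interp}
\|f\|^2\le\tau^{1/2}\|f\|_\chi^2+\tau^{-3}\|e^{3\delta H}f\|^2 .
\end{equation}
Suppose that $\lambda t\ge1$. We average \eqref{mono} over $s\in[t/2,t]$, and then use \eqref{interp} with $\tau=\lambda t$ and \eqref{obs}. This yields
$$
E(t)\lesssim(\lambda t)^{-1/2}E(t/2)+(\lambda t)^{-3}\sup_{[0,t]}W+\int_{t/2}^t\Sigma .
$$
If $\lambda t\ge64$, we apply this six times and finish with $E\le W$. If $\lambda t<64$, the bound $E\le W$ suffices. We have used only \eqref{mono}, \eqref{obs} and \eqref{interp}, and these may first be integrated over $|\xi|\ge1$. This gives the last assertion.
\end{proof}

\section{Linear decay theory in $L^\infty_{z,v}L^2_y$}\label{sec3}

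We now bound the weighted quantity $W$ and pass from $L^2_{z,v}$ to $L^\infty_{z,v}$.

\begin{theorem}\label{thmI2}
Under \eqref{data}, the solution of \eqref{lin} satisfies
$$
\|wh(t)\|_{L^\infty L^2}\lesssim\CA(1+t)^{-1/2},\qquad \sup_{t,\xi}W\lesssim\CA^2 .
$$
Moreover there is a function $E_1\ge0$ such that
\begin{equation}\label{freq}
E(t,\xi)\lesssim\CA^2\ind_{|\xi|\le1}(1+|\xi|^2t)^{-3}+E_1(t,\xi),\qquad \int E_1\,d\xi\lesssim\CA^2(1+t)^{-2}.
\end{equation}
\end{theorem}

Follow the path backward from $(t,x,v)$. Let $t\ge t_1>t_2>\dots>0$ be its times of contact with the ground, where $t_1=t$ exactly when $z=0$ and $v_3>0$. Let $n(s)$ be the number of $t_i>s$, and put
$$
\Gamma_{s,t}=\exp\Big(-\int_s^t\rho(Z)\nu(V)\,ds'\Big),\qquad \alpha_i=\alpha(1-\alpha)^{i-1},\qquad\text{so that }\sum_i\alpha_i\le1 .
$$
We take $0^0=1$ and $V(0)=V(0+)$. The mild form of \eqref{lin} is
\begin{multline}\label{duhamel}
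h(t,x,v)=(1-\alpha)^{n(0)}\Gamma_{0,t}\,h_0(X(0),V(0))\\
+\int_0^t(1-\alpha)^{n(s)}\Gamma_{s,t}\,(\rho Kh+S)(s,X(s),V(s))\,ds\\
+\sqrt{2\pi}\sum_i\alpha_i\Gamma_{t_i,t}\,\mu(V(t_i))\,j[h](t_i,Y(t_i)).
\end{multline}
Let $K_+$ be the operator $K$ with all its signs taken positive:
$$
K_+u=\iint B\big[u(v')\mu(v_*')+\mu(v')u(v_*')+\mu(v)u(v_*)\big]d\omega dv_* .
$$
The variable $y$ enters \eqref{duhamel} only through translations. As in \cite{SZ}, Minkowski's inequality therefore shows that each of the pairs
\begin{equation}\label{pairs}
(u,\sigma)=\big(\|h\|_{L^p_y},\|S\|_{L^p_y}\big),\qquad\big(|\hat h(\xi)|,|\hat S(\xi)|\big),\qquad\big(|h|,|S|\big)
\end{equation}
satisfies one and the same inequality:
\begin{multline}\label{scalar}
u(t,x,v)\le\Gamma_{0,t}\,u(0,X(0),V(0))+\int_0^t\Gamma_{s,t}\,(\rho K_+u+\sigma)(s,X(s),V(s))\,ds\\
+\sqrt{2\pi}\sum_i\alpha_i\Gamma_{t_i,t}\,\mu(V(t_i))\,j[u](t_i,Y(t_i)).
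\end{multline}
In the first two cases we regard $u$ and $\sigma$ as functions which are constant in $y$.

After multiplication by the weight, the damping factor becomes
$$
\Gamma^w_{s,t}=\frac{w(t)}{w(s)}\Gamma_{s,t}=\exp\Big(-\int_s^t\Lambda\Big),\qquad \Lambda=\rho\nu+|\vartheta'|(1+H).
$$
We need four lemmas.

\begin{lemma}\label{damp}
The mean of $\rho\nu$ over a flight is at least $c(1+H)^{-5/2}$. For $k\ge0$ and $0\le s\le t$,
\begin{gather}
\Gamma^w_{s,t}\lesssim e^{-c(1+H)^{-5/2}(t-s)},\qquad (1+t)^k\,\Gamma^w_{s,t}\le C_k(1+s)^k(\Gamma^w_{s,t})^{1/2},\label{d1}\\
\int_0^t(\Gamma^w_{s,t})^{1/2}\Big(\rho\nu+\frac{\rho^{1/2}\nu}{1+s}\Big)(Z(s),V(s))\,ds\lesssim1 .\label{d2}
\end{gather}
\end{lemma}

\begin{lemma}\label{Klem}
For each $\eta>0$ there is $N$ such that, for all $t$ and all bounded $U(v)\ge0$,
$$
wK_+(U/w)\le\eta\,\nu\sup U+N\ind_{|v|\le N}\int_{|v_*|\le N}U(v_*)\,dv_* .
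$$
\end{lemma}

\begin{lemma}\label{exist}
Under \eqref{data}, equation \eqref{duhamel} has a unique solution for which $\|wh\|_{L^\infty(L^1\cap L^\infty)}$ is bounded on bounded time intervals.
\end{lemma}

\begin{lemma}\label{boot}
Fix $k\ge0$. Let $u\ge0$ satisfy \eqref{scalar}, with $wu$ bounded on bounded time intervals. Suppose that $wu|_{t=0}\le\CA$ and $w\sigma\le\CA\rho^{1/2}\nu(1+t)^{-k-1}$. Suppose also that for every $N$,
\begin{equation}\label{local}
\sup_{y_0}\iint_{|y-y_0|,\,z,\,|v|\le N}u(t,x,v)\,dxdv\le C_N\CA(1+t)^{-k}.
\end{equation}
Then $wu\lesssim\CA(1+t)^{-k}$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thmI2}]
By \eqref{data} and Plancherel's theorem,
\begin{equation}\label{Sig}
\Sigma(t,\xi)\lesssim\CA^2(1+t)^{-2},\qquad\int\Sigma(t,\xi)\,d\xi\lesssim\CA^2(1+t)^{-3}.
\end{equation}
Both bounds are integrable in time. So \eqref{mono} gives $E\lesssim\CA^2$ and $\int E\,d\xi\lesssim\CA^2$. Hence \eqref{local} holds with $k=0$ for $u=|\hat h(\xi)|$, uniformly in $\xi$, and for $u=\|h\|_{L^2_y}$. Lemma \ref{boot} shows that $wu\lesssim\CA$ in both cases. Consequently $W\lesssim\CA^2$ and $\int W\,d\xi\lesssim\CA^2$.

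Now Theorem \ref{thmL2} and \eqref{Sig} give \eqref{freq}. In particular $\int E\,d\xi\lesssim\CA^2(1+t)^{-1}$. Thus \eqref{local} holds for $u=\|h\|_{L^2_y}$ with $k=\frac12$, and one more application of Lemma \ref{boot} finishes the proof.
\end{proof}

We turn to the proofs of the lemmas.

\begin{proof}[Proof of Lemma \ref{damp}]
A flight lasts for the time $2\upsilon$, where $\upsilon=\sqrt{v_3^2+2z}\le\sqrt{2H}$. If $\upsilon^2\le2$, it stays in $\{z\le1\}$. Otherwise it spends there the time $2(\upsilon-\sqrt{\upsilon^2-2})\ge2/\upsilon$. In both cases the fraction of time spent in $\{z\le1\}$ is at least $1/(2+2H)$. Since $\nu\gtrsim(1+H)^{-3/2}$, the first assertion follows. Counting the complete periods in $[s,t]$, we get
$$
\int_s^t\rho\nu\ge c(1+H)^{-5/2}(t-s-2\upsilon)\ge c(1+H)^{-5/2}(t-s)-C .
$$
This is the first bound in \eqref{d1}. Next, $|\vartheta'|\gtrsim(1+t)^{-6/5}$ on $[0,t]$, and
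$$
(1+H)^{-5/2}+(1+t)^{-6/5}(1+H)\ge(1+t)^{-6/7}.
$$
Therefore $\Gamma^w_{s,t}\lesssim\exp(-c(t-s)(1+t)^{-6/7})$. This gives the second bound in \eqref{d1} for $s\le t/2$, and for $s\ge t/2$ that bound is obvious. Finally,
$$
\rho^{1/2}\nu(1+s)^{-1}\le\rho\nu+\nu(1+s)^{-2}\lesssim\Lambda,\qquad\int_0^t(\Gamma^w_{s,t})^{1/2}\Lambda\,ds\le2,
$$
which proves \eqref{d2}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Klem}]
Let $\mu_0(v)=e^{-(1-\beta_0)|v|^2/2}$. By conservation of energy and $\frac12\le\vartheta\le\beta_0$,
$$
wK_+(U/w)\le\iint Be^{-|v_*|^2/4}\big[\mu_0(v_*')U(v')+\mu_0(v')U(v_*')+\mu_0(v)U(v_*)\big]d\omega dv_* .
$$
We discard the set where $|v_*|>1/\epsilon$, or $|v-v_*|<\epsilon$, or $\min\{|\cos\theta|,|\sin\theta|\}<\epsilon$. By Lemma \ref{known} it contributes $O(\epsilon+\epsilon^{3+\gamma})\,\nu\sup U$, which is at most $\frac\eta2\nu\sup U$ for small $\epsilon$.

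On the remaining set, $|v'-v_*|$ and $|v_*'-v_*|$ are at least $\epsilon|v-v_*|$. The three factors $\mu_0$ therefore tend to zero uniformly as $|v|\to\infty$. This settles the case of large $|v|$.

For bounded $v$, the kernel and all the velocities are bounded on the remaining set. The image of $\ind_{|\cos\theta|\ge\epsilon}\,d\omega dv_*$ under $v'-v$ is invariant under rotations, and $|v'-v|=|v-v_*||\cos\theta|$. So this image has density at most $4\pi\epsilon^{-3}$. The same argument applies to $v_*'$, because $|v_*'-v|=|v-v_*||\sin\theta|$. This gives the integral term.
\end{proof}

\begin{proof}[Proof of Lemma \ref{exist}]
Start the formula \eqref{duhamel} at a time $t_0$, and work on $[t_0,t_0+\tau]$. Let $[h]$ and $[h]_j$ be the suprema over this interval of $\|wh\|_{L^\infty(L^1\cap L^\infty)}$ and of $\|j[h]\|_{L^1\cap L^\infty}$. Note that $[h]_j\lesssim[h]$. The terms containing the datum and the source are bounded, by \eqref{d2}. Call $\mathcal Th$ the sum of the other terms. Minkowski's inequality and Lemma \ref{Klem} give
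\begin{equation}\label{short}
[\mathcal Th]\le\epsilon[h]+C_0[h]_j,\qquad[\mathcal Th]_j\le C\epsilon[h]+C\tau^2[h]_j,
\end{equation}
with $\epsilon=\eta+C_\eta\tau$. In the first bound we used that $w\mu\lesssim1$ on the ground. In the second we used that a particle arriving at the ground has an earlier contact in the interval only if $|v_3|\le\tau/2$. If first $\eta$ and then $\tau$ are small, $\mathcal T$ is a contraction for the norm $[h]+4C_0[h]_j$. As $\tau$ does not depend on $t_0$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{boot}]
Let $\varpi(t)=(t_*+t)^k$, where $t_*\ge1$ is chosen below and depends only on $k$ and $B$. Put $U=\varpi wu$. On an arbitrary bounded interval $[0,t^*]$ let
$$
\BU=\sup U,\qquad\BJ=\sup\varpi j[u],\qquad A_N(s,x)=\int_{|v|\le N}U(s,x,v)\,dv .
$$
These are finite, and no constant below depends on $t^*$. By \eqref{scalar} and Lemma \ref{damp},
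\begin{equation}\label{U1}
U\lesssim\CA+\BJ+\CK,\qquad\CK(t,x,v)=\int_0^t(\Gamma^w_{s,t})^{1/2}\,[\rho wK_+(U/w)](s,X(s),V(s))\,ds .
\end{equation}

\medskip\noindent\emph{Estimate on $\CK$.}
Apply Lemma \ref{Klem}, and call its constant $N_0$. By \eqref{d2}, the first term in that lemma contributes $O(\eta)\BU$ to $\CK$. In the second term $|V(s)|\le N_0$, so that $\rho(Z(s))\le e^{N_0^2/2-H}$. By \eqref{d1}, the corresponding integrand is at most
$$
C_{N_0}\BU\,e^{-H}e^{-c(1+H)^{-5/2}(t-s)} .
$$
Its integral is small if $H$ is large. Its integral over large values of $t-s$ is small uniformly in $H$. Hence for each $\eta>0$ there is $N$ such that
\begin{equation}\label{C1}
\CK\le\eta\BU+N\ind_{H\le N}\int_{(t-N)_+}^tA_N(s,X(s))\,ds .
\end{equation}
In particular $\CK\lesssim\BU$.

\medskip\noindent\emph{Estimate on the averages of $\CK$.}
We claim that for all $N_1$ and all $\eta>0$,
\begin{equation}\label{C2}
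\int_{|v|\le N_1}\CK(t,x,v)\,dv\le\eta\BU+C_{N_1,\eta}\CA .
\end{equation}
By \eqref{C1}, it suffices to prove such a bound, for each fixed $N$, for the integral of $A_N(t-\tau,X(t-\tau))$ over $\{(\tau,v):0<\tau<\min\{t,N\},\ H\le N\}$. Let $\upsilon=\sqrt{v_3^2+2z}$. After $i$ contacts, at time $t-\tau$, we have
$$
Y=y-\tau v_h,\qquad V_3=v_3+\tau-2i\upsilon,\qquad Z=\tfrac12(\upsilon^2-V_3^2),
$$
and therefore
$$
\pa_{v_3}Z=v_3-(1-2iv_3/\upsilon)V_3 .
$$
Let $0<\epsilon\le\frac12$, and discard the set where $\tau<\epsilon$ or $|v_3|<\epsilon$. Then $i\le1+N/(2\epsilon)$. For fixed $v$ and $i$, the function $\pa_{v_3}Z$ is affine in $\tau$. If $|\pa_{v_3}Z|\le\epsilon^3$ at some $\tau$, then the absolute value $|1-2iv_3/\upsilon|$ of its slope is at least $\epsilon/(2\sqrt{2N})$, since $|V_3|\le\sqrt{2N}$. Summing over $i$, we see that the set where $|\pa_{v_3}Z|\le\epsilon^3$ has measure at most $C_N\epsilon$. We discard it too. The discarded sets contribute at most $C_N\epsilon\BU$.

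On the remaining set, for fixed $\tau$ and $i$, the map $v\mapsto(Y,Z)$ has Jacobian at least $\epsilon^5$ in absolute value. Its multiplicity is at most $C_{N,\epsilon}$. Indeed, the expression for $Z$ has second derivative in $v_3$ bounded by $C_{N,\epsilon}$ on $\epsilon\le|v_3|\le\sqrt{2N}$. By Rolle's theorem, two preimages whose components $v_3$ have the same sign are then at distance at least $\epsilon^3/C_{N,\epsilon}$. The area formula and \eqref{local} bound the remaining integral by $C_{N,\epsilon}\CA$. This proves \eqref{C2}.

\medskip\noindent\emph{Estimate on $\BJ$.}
Take $z=0$ and $v_3<0$ in \eqref{scalar}. Then $t_i=t-2i|v_3|$ and $\Gamma_{t_i,t}=e^{-ir(v)}$, where $r(v)$ is the integral of $\rho\nu$ over one flight. By Lemma \ref{damp}, $r(v)\gtrsim|v_3|(1+|v|)^{-5}$. Multiplying by $\varpi|v_3|$ and integrating in $v$, we obtain
$$
\BJ\le\theta_*\BJ+C\CA+C\sup_{t,y}\int_{v_3<0}|v_3|e^{-|v|^2/4}\,\CK(t,y,0,v)\,dv,
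$$
where
$$
\theta_*=\sqrt{2\pi}\int_{v_3<0}|v_3|\mu(v)\,\sup_{i\ge1}\Big[e^{-ir(v)}\Big(1+\frac{2i|v_3|}{t_*}\Big)^k\Big]dv .
$$
The supremum over $i$ is bounded by a polynomial in $|v|$, uniformly for $t_*\ge1$. It tends to $e^{-r(v)}<1$ as $t_*\to\infty$. Since $\sqrt{2\pi}\int_{v_3<0}|v_3|\mu\,dv=1$, we can fix $t_*$ so that $\theta_*<1$. In the integral of $\CK$ we use $\CK\lesssim\BU$ for large $|v|$, and \eqref{C2} for the rest. We conclude that for every $\eta>0$,
\begin{equation}\label{J1}
\BJ\le\eta\BU+C_\eta\CA .
\end{equation}

\medskip
To finish, we integrate \eqref{U1} in $v$ and use \eqref{C2} and \eqref{J1}. This gives $A_N\le\eta'\BU+C_{N,\eta'}\CA$ for all $N$ and $\eta'>0$. We insert this bound in \eqref{C1}, and the result in \eqref{U1}:
$$
\BU\le C(\eta+N^2\eta')\BU+C_{\eta,\eta'}\CA,\qquad N=N(\eta).
$$
Choosing first $\eta$ and then $\eta'$ small, we get $\BU\lesssim\CA$.
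\end{proof}

\section{Linear decay theory in $L^\infty_{z,v}L^\infty_y$}\label{sec4}

Hypothesis \eqref{local} is local in $y$. For this reason the supremum norm decays faster than the $L^2$ norm, with no regularity assumption on the data.

\begin{theorem}\label{thmII}
Under \eqref{data}, the solution of \eqref{lin} satisfies
$$
\|wh(t)\|_{L^\infty L^\infty}\lesssim\CA(1+t)^{-1}.
$$
\end{theorem}

\begin{proof}
Write $h=h^{low}+h^{high}$, where $h^{low}$ contains the frequencies $|\xi|\le1$. By Minkowski's inequality, \eqref{freq} and the Cauchy--Schwarz inequality,
$$
\sup_y\|h^{low}(t,y)/M\|\lesssim\int_{|\xi|\le1}E^{1/2}d\xi\lesssim\CA\int(1+|\xi|^2t)^{-3/2}\ind_{|\xi|\le1}\,d\xi+\Big(\int E_1\,d\xi\Big)^{1/2}.
$$
The right side is $O(\CA(1+t)^{-1})$. By \eqref{freq} we also have $\|M^{-1/2}h^{high}\|_{L^2_{x,v}}\lesssim\CA(1+t)^{-1}$. Thus $u=|h|$ satisfies \eqref{local} with $k=1$, and Lemma \ref{boot} applies.
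\end{proof}

\section{Nonlinear decay theory and global existence}\label{sec5}

The nonlinear term carries the factor $\rho^{1/2}\nu$ which is required in \eqref{data}.

\begin{lemma}\label{nonlin}
For $1\le p\le\infty$,
$$
\Big\|\frac{wQ(h_1,h_2)}{\rho^{1/2}\nu}\Big\|_{L^\infty L^p}\lesssim\|wh_1\|_{L^\infty L^{2p}}\|wh_2\|_{L^\infty L^{2p}} .
$$
\end{lemma}

\begin{proof}
At a given height, $w(v')w(v_*')=w(v)w(v_*)$. The inequalities of Minkowski and H\"older in $y$ therefore give
$$
w\|Q(h_1,h_2)\|_{L^p_y}\le2\|wh_1\|_{L^\infty L^{2p}}\|wh_2\|_{L^\infty L^{2p}}\iint\frac{B}{w(v_*)}\,d\omega dv_* .
$$
Since $1/w(v_*)\le\rho^{1/2}e^{-|v_*|^2/4}$, the integral is $O(\rho^{1/2}\nu)$ by Lemma \ref{known}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
There are three steps.

\medskip
\textbf{Step 1. Existence and decay.}
Consider the Banach space with norm
$$
\|h\|_*=\sup_{t\ge0}\Big[(1+t)^{1/2}\|wh\|_{L^\infty L^2}+(1+t)\|wh\|_{L^\infty L^\infty}\Big].
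$$
The source $S=\frac12[Q(h_1,h_2)+Q(h_2,h_1)]$ is microscopic. By Lemma \ref{nonlin} with $p=1$ and $p=\infty$, it satisfies \eqref{data} with $\CA=C\|h_1\|_*\|h_2\|_*$. Let $\mathcal M[h]$ be the solution of \eqref{lin} with datum $F_0-M$ and source $Q(h,h)$. Theorems \ref{thmI2} and \ref{thmII} give
$$
\|\mathcal M[h]\|_*\le C_1(\eps+\|h\|_*^2),\qquad\|\mathcal M[h_1]-\mathcal M[h_2]\|_*\le C_1\|h_1+h_2\|_*\|h_1-h_2\|_* .
$$
For small $\eps_0$, the map $\mathcal M$ is a contraction of the ball of radius $2C_1\eps$. Its fixed point solves \eqref{pert}. Since $w\ge e^{\beta H}$, we obtain \eqref{rates} for $p=2$ and $p=\infty$. The other values of $p$ follow from H\"older's inequality.

\medskip
\textbf{Step 2. Uniqueness.}
Let $F_1,F_2$ be mild solutions with $|F_1|,|F_2|\lesssim e^{-c_0H}$ on a bounded time interval. We may assume $c_0<1$. Put $u=|F_1-F_2|$. Along a flight, the derivative of $u$ is at most
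$$
\mathcal Qu=C\iint B\big[u(v')e^{-c_0H_*'}+e^{-c_0H'}u(v_*')+u(v)e^{-c_0H_*}+e^{-c_0H}u(v_*)\big]d\omega dv_*,
$$
where $H_*,H',H_*'$ are the energies of $v_*,v',v_*'$. At each contact, $u$ satisfies \eqref{BC} with ``$\le$'' in place of ``$=$''.

Suppose that $u(t_0)=0$. On $[t_0,t_0+\tau]$ we use the weight
$$
\tilde w=\exp\Big[c_0\Big(1-\frac{t-t_0}{2\tau}\Big)(1+H)\Big].
$$
As in Lemma \ref{nonlin}, $\tilde w\,\mathcal Qu\lesssim(1+H)\sup\tilde wu$. Moreover $\int_{t_0}^t(1+H)\,\tilde w(t)\tilde w(s)^{-1}ds\le2\tau/c_0$. Integrating along paths as for \eqref{short}, we obtain
$$
\sup\tilde wu\le C\tau\sup\tilde wu+C\sup j[u],\qquad\sup j[u]\le C\tau\sup\tilde wu+C\tau^2\sup j[u].
$$
Hence $u=0$ on the interval if $\tau$ is small, and $\tau$ does not depend on $t_0$. Repeating the argument gives $F_1=F_2$.

\medskip
\textbf{Step 3. Positivity.}
Let $u=\max\{-F,0\}$. Along a flight its derivative is $-\ind_{F<0}Q(F,F)$. We have
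$$
-F(v')F(v_*')\le u(v')|F(v_*')|+|F(v')|u(v_*'),\qquad\ind_{F(v)<0}F(v)F(v_*)\le u(v)|F(v_*)| .
$$
So the derivative is at most $\mathcal Qu$, with $c_0=\beta$. Since the coefficients in \eqref{BC} are nonnegative, $u$ satisfies the same boundary inequality as in Step 2. If $F_0\ge0$, then $u(0)=0$, and the argument of Step 2 gives $u=0$.
\end{proof}

\section{Large-time profile and optimality of the rates}\label{sec6}

In this section constants may depend on $\alpha$ and on $\CA$. We have $(H,1)=\frac52$, $(H,H)=\frac{35}4$ and $(v_\parallel^2,H)=\frac72$. It follows that
$$
\Pi_0(v_\parallel H)=\tfrac72v_\parallel,\qquad\Pi_0(v_\parallel^2)=\tfrac25H,\qquad\Pi_0(v_\parallel v_\perp)=0 .
$$
Thus, for every $\alpha$, the modes $e_l$ form an orthonormal basis of $\CN_\alpha$, and the functions
$$
\varphi_l=(v_\parallel-\mathsf c_l)e_l
$$
are orthogonal to $\CN_\alpha$. The boundary term in \eqref{green} vanishes for $f=ge_l$. Hence the coefficients $g_l=(g,e_l)$ of a solution of \eqref{geq} satisfy
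\begin{equation}\label{cons}
g_l'+i\mathsf c_l|\xi|g_l=-i|\xi|(g,\varphi_l).
\end{equation}

\begin{lemma}\label{corr}
There are real functions $\Phi_l(z,v)=O(e^{(1-\beta)H})$, with the same parity in $v_\perp$ as $\varphi_l$, such that
\begin{equation}\label{dual}
\frac d{dt}(g,\Phi_l)=-(g,\varphi_l)-i|\xi|(v_\parallel g,\Phi_l)+(\hat S/M,\Phi_l)
\end{equation}
for every solution of \eqref{lin}. The numbers $\kappa_l=(\varphi_l,\Phi_l)$ do not depend on the direction of $\xi$.
\end{lemma}

\begin{proof}
Fix the direction which defines $v_\parallel$. Solve \eqref{lin} with $S=0$ and datum $\eta(y)M\varphi_l$, where $\eta\in C_c^\infty$ is radial with integral one. Let $\varphi^t$ be the corresponding solution of \eqref{geq} at frequency zero. It is real, it keeps the parity of $\varphi_l$, and $\Pi_\alpha\varphi^t=0$ by \eqref{green}. Therefore \eqref{obs2} gives \eqref{obs} with $\lambda$ replaced by $1$. The proof of Theorem \ref{thmL2} and the bound on $W$ in Theorem \ref{thmI2} show that $\|\varphi^t\|\lesssim(1+t)^{-3/2}$. By Lemma \ref{boot},
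$$
|\varphi^t|\lesssim e^{(1-\beta)H}(1+t)^{-3/2}.
$$
So $\Psi=\int_0^\infty\varphi^t\,dt$ converges. It solves $T\Psi+\rho L\Psi=\varphi_l$, with the boundary condition in \eqref{geq}.

Put $\Phi_l(z,v)=\Psi(z,Rv)$. The reflection $R$ commutes with $L$, anticommutes with $T$, and fixes $\varphi_l$. Hence $T\Phi_l=\rho L\Phi_l-\varphi_l$. We apply \eqref{green} to $f=g\Phi_l$. The terms with $L$ cancel by symmetry. In the boundary term, the halves $v_3>0$ and $v_3<0$ have opposite signs, and up to this sign each equals
$$
(1-\alpha)\int_{v_3<0}g\Psi|v_3|\mu\,dv+\frac\alpha{\sqrt{2\pi}}\,g_\flat\Psi_\flat .
$$
This proves \eqref{dual}. The last assertion follows from invariance under horizontal rotations.
\end{proof}

\begin{proof}[Proof of Theorem \ref{profile}]
Let $h$ be any solution of \eqref{lin} under \eqref{data}. By Section \ref{sec5}, this includes $h=F-M$. Fix $N\ge1$. In Steps 1 and 2, $o(1)$ denotes a quantity which tends to zero as $t\to\infty$, uniformly for $0<|\xi|^2t\le N$. Put $g^\circ=g-\Pi_\alpha g$. For large $t$ we have $|\xi|\le\xi_0$, so that \eqref{obs2} and \eqref{Sig} give
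\begin{equation}\label{gcirc}
\int_0^\infty\|g^\circ(s)\|_\chi^2\,ds\lesssim1 .
\end{equation}

\medskip
\textbf{Step 1. The conserved modes.}
Define
$$
Y_l(s)=e^{i\mathsf c_l|\xi|s}\big[g_l(s)-i|\xi|(g(s),\Phi_l)\big],\qquad\kappa_{ll'}=\big((v_\parallel-\mathsf c_l)e_{l'},\Phi_l\big).
$$
Then $Y_l=O(1)$ and $\kappa_{ll}=\kappa_l$. By \eqref{cons} and \eqref{dual},
$$
e^{-i\mathsf c_l|\xi|s}Y_l'=-|\xi|^2\big((v_\parallel-\mathsf c_l)g,\Phi_l\big)-i|\xi|(\hat S/M,\Phi_l).
$$
We insert $g=\sum g_{l'}e_{l'}+g^\circ$. Since $\|\chi^{-1/2}(1+|v|)\Phi_l\|<\infty$, we find
$$
Y_l'=-|\xi|^2\sum_{l'}\kappa_{ll'}e^{i(\mathsf c_l-\mathsf c_{l'})|\xi|s}Y_{l'}+O\Big(|\xi|^3+|\xi|^2\|g^\circ\|_\chi+\frac{|\xi|}{1+s}\Big).
$$
By \eqref{gcirc}, the integral of the error over $[0,t]$ is at most $C_N|\xi|\log(2+t)=o(1)$. In particular $\int_0^t|Y_l'|\le C_N$. One integration by parts then shows that each term with $\mathsf c_l\ne\mathsf c_{l'}$ has integral at most $C_N|\xi|$ over any $[0,s]\subset[0,t]$. The only other terms with $l\ne l'$ contain $\kappa_{01}$ or $\kappa_{10}$, and these vanish by parity in $v_\perp$. Thus
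$$
Y_l(s)=Y_l(0)-\kappa_l|\xi|^2\int_0^sY_l+o(1)\qquad\text{uniformly for }s\le t .
$$
By dominated convergence, $Y_l(0)=m_l+o(1)$. Gronwall's inequality now gives
\begin{equation}\label{gl}
g_l(t)=m_l\,e^{-i\mathsf c_l|\xi|t-\kappa_l|\xi|^2t}+o(1).
\end{equation}
The sign of $\kappa_l$ has not been used. To determine it, fix the direction of $\xi$, and apply \eqref{gl} and \eqref{L2decay} to a solution with $S=0$ and $m_l=1$. Letting $t\to\infty$ with $|\xi|^2t=N$, we get $e^{-\kappa_lN}\lesssim N^{-3/2}$ for all $N$. Hence $\kappa_l>0$.

\medskip
\textbf{Step 2. The remainder.}
By \eqref{gcirc} there is $s\in[t-t^{1/4},t]$ with $\|g^\circ(s)\|^2_\chi\lesssim t^{-1/4}$. Since $W$ is bounded, \eqref{interp} gives $\|g^\circ(s)\|=o(1)$. Now $E=\|g^\circ\|^2+\sum|g_l|^2$, and $g_l'=O(|\xi|)$ by \eqref{cons}. From \eqref{mono} and \eqref{Sig} we deduce
\begin{equation}\label{rem}
\|g^\circ(t)\|^2\le\|g^\circ(s)\|^2+C|\xi|t^{1/4}+C\int_s^t\Sigma=o(1).
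\end{equation}

\medskip
\textbf{Step 3. Conclusion.}
By \eqref{gl} and \eqref{rem}, the integral of $\|g-\hat\Theta\|^2$ over $|\xi|^2t\le N$ is $o(t^{-1})$. By \eqref{freq} and $\kappa_l>0$, its integral over the complement is at most $C(N^{-2}t^{-1}+t^{-2})$. We let $t\to\infty$ and then $N\to\infty$. Plancherel's theorem gives the first assertion.

The mode $e_0$ does not depend on $\xi$. So the function $n(t,y)=\iint e_0(F-M)\,dzdv$ satisfies
$$
\Big\|n(t)-\frac{m_0}{4\pi\kappa_0t}\,e^{-|y|^2/(4\kappa_0t)}\Big\|_{L^2_y}=o(t^{-1/2}).
$$
If $m_0\ne0$, the $L^2$ norm of $n(t)$ on the disc $|y|\le\sqrt t$ is therefore at least $ct^{-1/2}$ for large $t$. For $2\le p\le\infty$, the inequalities of H\"older and Minkowski give
$$
t^{-1+\frac1p}\lesssim\|n(t)\|_{L^p_y}\lesssim\|e^{\beta H}(F(t)-M)\|_{L^\infty L^p}.
$$
This is the lower bound.
\end{proof}

\end{document}
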